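\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\OO}{\mathcal O}
\newcommand{\fG}{\mathfrak G}
\newcommand{\fJ}{\mathfrak J}
\newcommand{\fK}{\mathfrak K}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}

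\begin{document}

\title{Quot functors for non-separated Artin stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cX$ be a finitely presented Artin stack over an algebraic space, with arbitrary stabilizers. We prove that the Quot functors of $\cX$ are algebraic spaces if and only if $\cX$ satisfies a valuative criterion, in which uniqueness of limits is replaced by connectedness of the space of limits. This holds both for quotients with proper support and for quotients with universally closed support. In the second case the criterion is satisfied by some stacks for which Grothendieck's existence theorem is false.
\end{abstract}

\maketitle
\tableofcontents

\section{Statement of results}

Let $S$ be an algebraic space and let $\cX$ be an Artin stack of finite presentation over $S$. As in \cite{LMB}, the diagonal of a stack is quasi-compact and separated. We treat two conditions on supports at once: the word \emph{complete} may be read as \emph{universally closed} throughout, or as \emph{proper} throughout. For a finitely presented $\OO_\cX$-module $\cF$, let
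\[
Q=Q(\cF/\cX/S)
\]
be the functor whose points with values in an $S$-scheme $T$ are the quotients $\cF_T\to\cG$ on $\cX_T$ such that
\begin{enumerate}
\item $\cG$ is finitely presented and flat over $T$,
\item the support of $\cG$ is complete over $T$.
\end{enumerate}
With the second reading this is the functor of Olsson and Starr \cite{OS}. The two readings agree when $\cX$ is separated. The first is the one suited to affine stabilizers of positive dimension, as in the theory of invariant Hilbert schemes.

\begin{defn}\label{defn-cl}
Let $R$ be a henselian valuation ring over $S$, with fraction field $K$. A \emph{degeneration} over $R$ is a stack $\cY$, finite and finitely presented over $\cX_R$ and flat over $R$, which admits an $R$-morphism $\Spec K\to\cY$ with dense image.

We say that $\cX/S$ has \emph{connected limits} if the following holds for all such $R$ and $\cY$: if the closed fiber of $\cY$ has a complete connected component, then that fiber is connected and $\cY$ is complete over $R$.
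\end{defn}

For a quotient stack $[X/G]$, the basic example of a degeneration comes from the closure in $X_R$ of the orbit of a $K$-point.

\begin{thm}\label{thm-main}
The following are equivalent.
\begin{enumerate}
\item $\cX/S$ has connected limits.
\item For every $S$-scheme $T$ and every finitely presented module $\cF$ on $\cX_T$, the functor $Q(\cF/\cX_T/T)$ is an algebraic space.
\end{enumerate}
These algebraic spaces are then separated and locally of finite presentation over $T$. If $S$ is excellent, it suffices to check (1) on complete discrete valuation rings. If $S$ is affine, it suffices to check (2) for $T=S$.
\end{thm}

\textbf{Remark:} For separated $\cX$, representability is due to Artin \cite{Art} for algebraic spaces, to Olsson and Starr \cite[theorem 1.1]{OS} for Deligne-Mumford stacks, and to Olsson \cite{Ols} for Artin stacks; see also \cite{Hall,HR}. Lundkvist and Skjelnes \cite{LS} showed that it fails for non-separated schemes. Positive results for non-separated stacks concern stacks with good moduli spaces, treated by S\ae d\'en St\aa hl \cite{SS} and by Alper, Hall and Rydh \cite{AHR1,AHR2}, and the formally proper stacks of Halpern-Leistner and Preygel \cite{HLP}.

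\medskip

All of these positive results rest on an existence theorem for coherent sheaves, such as \cite[proposition 2.1]{OS} or \cite{GZB}; further theorems of that kind are in \cite{AHL}. Such a theorem can fail for a stack with connected limits, even in characteristic zero (section \ref{sec-ex}). Our main step is that it remains true for quotients of an algebraic sheaf.

\begin{thm}\label{thm-exist}
Let $(A,\fm)$ be a complete noetherian local ring, let $\cX$ be of finite type over $A$ with connected limits, and let $\cF$ be coherent. Then completion is a bijection from quotients of $\cF$ with complete support to compatible systems of quotients of the sheaves $\cF/\fm^{n+1}\cF$ with complete support.
\end{thm}

The valuative assertion of \cite[theorem 1.1]{OS} also extends, and it can be supplemented by an algebraic counterpart of Fujiki's theorem on Douady spaces \cite{Fuj}.

\begin{thm}\label{thm-proper}
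Suppose that $\cX/S$ has connected limits and that $\cF$ has complete support. Then $Q\to S$ satisfies the valuative criterion for properness. If $S$ is noetherian, every irreducible component of $Q$ is proper over $S$.
\end{thm}

The criterion is easy to check in many cases.

\begin{cor}\label{cor-ex}
Let $S$ be excellent, and let complete mean universally closed. The Quot functors of $\cX/S$ are algebraic spaces in each of the following cases.
\begin{enumerate}
\item $\cX$ is separated over $S$.
\item There is a morphism from $\cX$ to a separated algebraic space $Y$ of finite type over $S$ with this property: for each complete discrete valuation ring $R$ over $Y$, the groups $H^0$ and $H^1$ of coherent sheaves on $\cX\times_Y\Spec R$ are finite $R$-modules.
\item $S$ is the spectrum of an algebraically closed field $k$, and $\cX(k)$ has finitely many isomorphism classes.
\end{enumerate}
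\end{cor}

Case (2) includes stacks with a separated good moduli space, by \cite[theorem 4.16]{Alp}, and all universally cohomologically proper morphisms in the sense of \cite{AHL}. Case (3) gives equivariant Quot spaces for every action with finitely many orbits, whether or not the group is reductive or the variety is separated.

\medskip

\textbf{Remark:} In \cite{OS} the stack need only be locally of finite presentation. For separated stacks this case reduces to ours, as explained at the start of \cite[section 2]{OS}. In general quasi-compactness cannot be dropped; see section \ref{sec-ex}. We do not address the quasi-projectivity proved in \cite[theorem 1.5]{OS}.

\medskip

\textbf{Remark:} The use of connectedness to algebraize formal objects goes back to Hironaka and Matsumura \cite{HM}. For $BG$ over a discrete valuation ring, a related algebraization property was studied by Hai and dos Santos \cite{HdS} under the name of prudence. Our treatment of versality by square-zero extensions follows the point of view of Hall \cite{Hall}, but it uses no finiteness of obstruction groups.

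\section{Generic gerbes}\label{sec-gerbes}

We begin with conventions. A \emph{DVR} is always a complete discrete valuation ring. Its fraction field is written $K$, and a \emph{finite extension} of it is its integral closure in a finite extension of $K$. A \emph{chart} is a smooth morphism from an affine scheme. Over a local ring, the subscript $0$ denotes the closed fiber.

Two standard facts are used without comment. First, any specialization in a noetherian scheme, possibly trivial, is the image of the spectrum of a DVR, whose residue field may be enlarged at will \cite[II.7.1.9 and $0_{\mathrm{III}}$.10.3.1]{EGA}. Second, if $\cY'\to\cY$ is proper and representable and $\cY$ is complete, then $\cY'$ is complete, and the converse holds if the morphism is surjective. In particular, completeness of a closed substack depends only on its underlying set and is preserved by finite unions.

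The next lemma is our substitute for Chow's lemma.

\begin{lem}\label{lem-chow}
Let $\cY$ be an integral stack of finite type over a noetherian ring $A$. There are an integral projective $A$-scheme $M$, dense opens $U\subset M$ and $\cU\subset\cY$, and a gerbe $\cU\to U$, such that the closure $\cY'\subset\cY\times_AM$ of the graph of $\cU\to M$ has the following properties.
\begin{enumerate}
\item The projection $f:\cY'\to M$ is flat, and $\cU$ is dense in each fiber over $U$.
\item There is a morphism $\sigma:V\to\cY'$ from an affine scheme such that $f\sigma$ is flat and quasi-finite, $f\sigma$ has the same image as $f$, and $\sigma(V_U)\subset\cU$.
\end{enumerate}
These properties persist when $U$ is shrunk and $\cU$ is replaced by its inverse image.
\end{lem}

\begin{proof}
Some dense open $\cU\subset\cY$ is a gerbe over an algebraic space $U$ \cite[Tag 06RC]{SP}, and we may take $U$ to be an affine scheme. Let $M$ be a projective closure of $U$. Apply the flattening theorem \cite[I.5.2.2]{RG} to a surjective chart of $\cY'$. Strict transforms commute with smooth pullback, so $f$ is flat after shrinking $U$ and blowing up $M$. Since $\cU$ is dense in the generic fiber of $f$, it is dense in the fibers over a dense open \cite[IV.9.5.3]{EGA}. This gives (1).

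Let $m\in f(\cY')$. Choose a chart $W\to\cY'$ and a closed point $w\in W_m$ at which $W_m$ is Cohen-Macaulay. If $m$ is the generic point, take $W$ to lie over $\cU$. After shrinking $W$, lifts of a system of parameters of $\OO_{W_m,w}$ define a flat, quasi-finite morphism $W\to\mathbb A^d_M$ sending $w$ to $(0,m)$. The image of the part of $W$ not lying over $\cU$ is constructible and misses the generic point, so it is nowhere dense.

There is a section of $\mathbb A^d_M$ near $m$ which passes through $(0,m)$ and generically avoids this image. Indeed, the image is empty if $m$ is generic, and otherwise the maximal ideal of $\OO_{M,m}$ is an infinite set. Pull back $W$ along the section. The result is flat and quasi-finite over $M$, has $m$ in its image, and has its generic fiber over $\cU$. Let $V$ be a finite disjoint union of such affine schemes whose images cover $f(\cY')$, and shrink $U$.
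\end{proof}

The morphism $\cY'\to\cY$ is projective and surjective. For a valuation ring $R$ and a morphism $a:\Spec R\to M$, write $\cY'_a=\cY'\times_{M,a}\Spec R$. This is an $R$-flat closed substack of $\cY_R$. If $R$ is a valuation ring over $A$ and $y\in\cU(K)$, then the image of $y$ in $U(K)$ extends uniquely to such a morphism $a$, and (1) shows that
\begin{equation}\label{eq-closure}
\text{the closure of $y$ in $\cY_R$ is the set underlying $\cY'_a$.}
\end{equation}

\begin{lem}\label{lem-crit}
Let $\cY$ be a stack of finite type over a noetherian ring $A$. There are an $A$-scheme $M$ of finite type, an open $U\subset M$ and a closed $B\subset M$ such that, for every $A$-scheme $T$, the stack $\cY_T$ is complete over $T$ if and only if the closure of $U_T$ is disjoint from $B_T$.
\end{lem}

\begin{proof}
By noetherian induction, $\cY$ is covered by finitely many locally closed substacks $\cU_j$, each obtained by applying lemma \ref{lem-chow} to an integral closed substack. Put $M=\coprod M_j$ and $U=\coprod U_j$, and let $B$ be the complement of the images of the $f_j$.

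By the valuative criterion, $\cY_T\to T$ is universally closed if and only if, for each valuation ring $R$ over $T$, the closure of every $K$-point of $\cY_R$ meets the closed fiber. Points of $U_j$ lift to $\cU_j$ after a field extension. So by \eqref{eq-closure} the condition says that no point of $U_T$ specializes to a point of $B_T$. As $U_T\to M_T$ is quasi-compact, this is the asserted condition.

For properness, choose a surjective chart $W\to\cY$. The stack $\cY_T$ is separated exactly when $W\times_\cY W\to W\times_AW$ becomes universally closed over $T$. So we add the triple attached to this morphism.
\end{proof}

\begin{cor}\label{cor-crit}
Let $\cY$ be a stack of finite presentation over an affine scheme $T$.
\begin{enumerate}
\item Completeness of $\cY$ is fpqc local on $T$ and is unaffected by nilpotent thickenings of $T$.
\item If $\cY$ is complete over a filtered limit of affine $T$-schemes $T_\lambda$, then it is complete over some $T_\lambda$.
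\item The set of points of $T$ with complete fiber is constructible.
\item If $T$ is noetherian and $\cY$ is not complete, then $\cY_R$ is not complete for some DVR $R$ over $T$. If $\cY$ is not universally closed, one can arrange that $\cY_R$ has a nonempty closed subset missing the closed fiber.
\end{enumerate}
\end{cor}

\begin{proof}
Descend $\cY$ to a noetherian ring and apply lemma \ref{lem-crit}. Cover $M$ by finitely many affines, on which $B=V(I)$ and $U$ is a finite union of principal opens $D(g)$. The condition says that, for each $g$, some element of $1+I\OO_{M_T}$ is killed by a power of $g$. Equivalently, $I$ and the $g$-power torsion generate the unit ideal. This gives (1) and (2). Over an integral noetherian base, the closure of $U$ has the closure of $U_s$ as its fiber for general $s$ \cite[IV.9.5.3]{EGA}, which gives (3). For (4), choose $a:\Spec R\to M$ with generic point in $U$ and closed point in $B$. The closed subset in the last assertion is $\cY'_a$.
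\end{proof}

\section{Lifting connected components}\label{sec-lift}

We say that $\cX$ satisfies (L) if the condition of definition \ref{defn-cl} holds whenever $R$ is a DVR.

Let $R$ be a DVR over $S$ and let $x\in\cX(K)$. Write $\cN(x)$ for the normalization of $\cX_R$ in $x$, that is, the relative spectrum of the integral closure of $\OO_{\cX_R}$ in $x_*\OO_{\Spec K}$. This construction commutes with smooth pullback. On a chart it is the normalization in a smooth $K$-space of finite type. Since $R$ is excellent, $\cN(x)$ is normal and finite over $\cX_R$.

Thus $\cN(x)$ is a degeneration. It has a finite surjection onto every degeneration whose dense point lies over $x$, and so does $\cN(x_{K'})$ for a finite extension $K'/K$. Therefore (L) need only be checked on the stacks $\cN(x)$, and for each $x$ it may be checked after a finite extension.

\begin{lem}\label{lem-ascent}
Condition (L) is stable under base change. If $\cX$ satisfies (L) and $\cY\to\cX$ is proper, representable and finitely presented, then $\cY$ satisfies (L).
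\end{lem}

\begin{proof}
The first assertion is clear. Let $y\in\cY(K)$ have image $x$. The direct image of $\OO_{\cN(y)}$ on $\cX_R$ is a finite subalgebra of $x_*\OO_{\Spec K}$ containing $\OO_{\cN(x)}$, so it equals $\OO_{\cN(x)}$. By Zariski's connectedness theorem, the proper morphism $\cN(y)\to\cN(x)$ is surjective with connected fibers. It therefore matches the connected components of the closed fibers, and the condition for $\cN(x)$ implies the condition for $\cN(y)$.
\end{proof}

For separated schemes the next proposition is \cite[III.5.5.1]{EGA}.

\begin{prop}\label{prop-lift}
Let $A$ be a complete noetherian local ring and let $\cY$ be a stack of finite type over $A$ satisfying (L). Every complete, open and closed substack $C\subset\cY_0$ is the closed fiber of an open and closed substack of $\cY$ which is complete over $A$.
\end{prop}

\begin{proof}
Suppose the result holds for the irreducible components of $\cY$. Then the union $\cZ$ of those which meet $C$ is complete, and its closed fiber is $C$ as a set. Every nonempty closed subset of $\cZ$ meets $C$, so the other components are disjoint from $\cZ$. We may therefore assume that $\cY$ is integral and $C\neq\emptyset$. We must show that $C=\cY_0$ and that $\cY$ is complete.

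Let $\eta\in\Spec A$ be the image of the generic point of $\cY$, and put $\delta=\dim\cY_\eta$. We use induction on $\delta$, and for each $\delta$ we treat first the case where $A$ is a DVR. Only closed substacks of base changes of the original stack will occur, so $\delta$ is bounded below. Apply lemma \ref{lem-chow} to $\cY$.

Suppose that $A$ is a DVR and $\dim M_\eta=0$. If $\eta$ is closed there is nothing to prove. Otherwise $\cY$ has a dense point $x$ over a finite extension of the fraction field of $A$. Then $\cN(x)\to\cY$ is finite and surjective, and (L) gives the result.

In all other cases, the proposition is already known for $\cY'_a$ whenever $a$ is a point of $M$ with values in a DVR. Indeed $\cY'_a$ is flat, and its generic fiber has dimension at most $\delta-\dim M_\eta$, the dimension of the generic fiber of the flat morphism $f$.

Call $m\in M$ \emph{good} if $\cY'_m$ has a complete connected component after some field extension. The fiber over a good point is complete and geometrically connected. To see this, choose $a:\Spec R\to M$ sending the generic point to the generic point and the closed point to $m$, where $R$ is a DVR whose residue field contains an algebraic closure of that extension. By \eqref{eq-closure}, $\cY'_a$ is a degeneration after a finite extension of $R$, and (L) applies to it.

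Let $C'\subset\cY'_0$ be the inverse image of $C$. Its image in $M_0$ is nonempty, open by flatness, and closed by completeness. Since $M$ is connected and proper over $A$, its closed fiber is connected. So $f(C')=M_0$, and every point of $M_0$ is good. The fibers over these points are connected, so $C'=\cY'_0$ and $C=\cY_0$.

Any $m\in M$ specializes to a point of $M_0$ along some $a:\Spec R\to M$, with $R$ a DVR. By the proposition for $\cY'_a$, that stack has a nonempty complete open and closed substack. This substack meets the generic fiber by flatness, so $m$ is good. Hence all fibers of $f$ are nonempty, complete and geometrically connected.

For an arbitrary DVR point $a$ of $M$, the stack $\cY'_a$ is now connected with nonempty complete closed fiber. So it is complete, again by the proposition for $\cY'_a$. By corollary \ref{cor-crit}(4), $\cY'$ is complete over $M$. Therefore $\cY'$ and $\cY$ are complete over $A$.
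\end{proof}

\section{Algebraization of quotients}\label{sec-alg}

This section proves theorem \ref{thm-exist}, assuming only that $\cX/A$ satisfies (L).

A \emph{formal sheaf} is a compatible system of coherent sheaves on the stacks $\cX\otimes A/\fm^{n+1}$. Equivalently, it assigns to each chart $\Spec B$ a finite module $\fG(B)$ over the $\fm$-adic completion $\wh B$, compatibly with base change. A smooth map of charts induces a flat map of completions. So kernels, images and annihilators are formed chart by chart, and $\cF\mapsto\wh\cF$ is exact. The map $B\to\wh B$ is regular \cite[IV.7.8.3]{EGA}, and $\wh B$ is quasi-excellent by a theorem of Gabber \cite{KS}.

An \emph{arc} of $\cX$ is a morphism $x:\Spec R\to\cX$, where $R$ is a DVR and $A\to R$ is local. A formal ideal $\fJ\subset\wh\OO_\cX$ pulls back to an ideal of $R$, and we say that $x$ \emph{kills} $\fJ$ if this ideal is zero. This is unaffected by finite extensions of $R$. Every arc lifts to a chart after a finite extension. Every prime of $\wh B$ is the kernel of the map $\wh B\to R$ given by some arc, since $\fm\wh B$ lies in the Jacobson radical. Hence two formal ideals killed by the same arcs have the same radical on every chart.

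In the next two statements, $\fJ$ is a formal ideal whose zero locus $Z_0\subset\cX_0$ is complete.

\begin{lem}\label{lem-arcs}
Let $x,y\in\cX(R)$ be arcs over the same $A$-algebra $R$, with $x_K\cong y_K$. If $x$ kills $\fJ$, then so does $y$.
\end{lem}

\begin{proof}
Put $\cN=\cN(x_K)$. As $\cN\to\cX_R$ is finite, both $x$ and $y$ lift to sections of $\cN$. Complete $\cN$ along its closed fiber over $R$, and let $\fJ_\cN$ be the ideal generated by $\fJ$. It is enough to prove that $\fJ_\cN=0$.

Choose a surjective chart $\Spec B\to\cN$ and an \'etale cover
\[
\Spec B'\longrightarrow\Spec B\times_{\cN,x}\Spec R .
\]
Since $x$ kills $\fJ$, the ideal $J=\fJ_\cN(B)$ maps to zero in $\wh{B'}$. The ring $B'$ is smooth over $R$ with nonempty closed fiber, so it has an $R$-algebra map to a finite extension of $R$. Let $\fq$ be the kernel and let $\fp\subset B$ be its inverse image.

The rings $B/\fp^n$ and $B'/\fq^n$ are finite over $R$, so they are unchanged by completion. Thus the complete local rings of $\wh B$ at $\fp\wh B$ and of $\wh{B'}$ at $\fq\wh{B'}$ are those of $B_\fp$ and $B'_\fq$. The dense point $\Spec K\to\cN$ is a flat morphism, by generic flatness. So $B_\fp\to B'_\fq$ is flat, and it is injective on completions. It follows that $J$ vanishes at the prime $\fp\wh B$, in the sense that its localization there is zero.

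Since $B$ is normal, $\wh B$ is a finite product of domains. So the annihilator of $J$ is generated by an idempotent, which is nonzero by the previous paragraph. These idempotents are compatible with smooth maps of charts. They define a nonempty open and closed substack $C\subset\cN_0$ along which $\fJ_\cN$ is zero. The stack $C$ is finite over a base change of $Z_0$, hence complete. By (L), $C=\cN_0$.
\end{proof}

\begin{prop}\label{prop-chow}
There is a reduced closed substack $\cZ\subset\cX$, complete over $A$, such that an arc kills $\fJ$ if and only if it lies in $\cZ$.
\end{prop}

\begin{proof}
It is enough to find $\cZ$ without requiring completeness. Its closed fiber is then $Z_0$ as a set, and proposition \ref{prop-lift} lets us replace $\cZ$ by a complete open and closed substack with the same arcs.

By noetherian induction, assume the result for the restriction of $\fJ$ to every closed substack other than $\cX$. We may then assume that $\cX$ is integral. It suffices to show that either every arc kills $\fJ$, or the arcs killing $\fJ$ all lie in a nowhere dense closed substack.

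Apply lemma \ref{lem-chow} to $\cY=\cX$. Call an arc of $\cX$ \emph{interior} if its generic point lies in $\cU$. An interior arc has an associated arc of $M$, and the two together form an arc of $\cY'$. Let $\Omega$ be the class of arcs of $M$ which, after a finite extension, are associated to an interior arc killing $\fJ$. Two $K$-points of $\cU$ over the same $K$-point of $U$ become isomorphic over a finite extension. So lemma \ref{lem-arcs} gives:
\begin{equation}\label{eq-omega}
\text{an interior arc kills $\fJ$ if and only if its associated arc is in $\Omega$.}
\end{equation}
We will show that $\Omega$ is cut out by a formal ideal on $M$.

Call an \'etale chart $\Spec B\to M$ \emph{small} if there is an ideal $H\subset\wh B$ with this property: an arc of $\Spec B$ with generic point over $U$ kills $H$ if and only if its image is in $\Omega$. We may replace $H$ by the intersection of those of its minimal primes which lie over $U$. Normalized in this way, $H$ is unique.

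If $B\to B'$ is \'etale, then $B'$ is also small, and we claim that its normalized ideal is $H\wh{B'}$. The minimal primes of this ideal lie over $U$ by flatness. The complete local rings of $\wh B/H$ are reduced by quasi-excellence, and those of $\wh{B'}/H\wh{B'}$ at maximal ideals are finite \'etale over them. So $H\wh{B'}$ is radical, which proves the claim.

Next we show that each $m\in M_0$ is in the image of a small chart. Let $E\subset M_0$ be the image of $\cY'\cap(Z_0\times M)$. It is closed because $Z_0$ is complete, and it contains the closed point of every arc in $\Omega$. If $m\notin E$, an affine neighborhood disjoint from $E$ is small, with $H$ the unit ideal.

If $m\in E$, then $m$ is in the image of $V$. By \cite[IV.18.12.1]{EGA}, there are an \'etale neighborhood $\Spec B$ of $m$ and an open $\Spec B_1\subset V\times_M\Spec B$ which is finite and faithfully flat over $\Spec B$. Put
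\[
H=\ker\bigl(\wh B\to\wh{B_1}/\fJ\wh{B_1}\bigr).
\]
Every arc of $\Spec B$ lifts to $\Spec B_1$ after a finite extension. By lying over, it kills $H$ if and only if some such lift kills $\fJ$. Since $\sigma(V_U)\subset\cU$, statement \eqref{eq-omega} shows that $B$ is small.

By \'etale descent modulo each power of $\fm$, the normalized ideals define a formal ideal on $M$. As $M$ is projective, it comes from a closed subscheme $W\subset M$ \cite[III.5.1.8]{EGA}. So an interior arc kills $\fJ$ if and only if its associated arc lies in $W$.

If $W\neq M$, no arc killing $\fJ$ meets the dense open of $\cU$ lying over $U\setminus W$. If $W=M$, every interior arc kills $\fJ$. On a chart $\Spec B$ of $\cX$, the minimal primes of $\wh B$ lie over $\cU$ by flatness. So in this case $\fJ(B)$ is nilpotent, and every arc kills $\fJ$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm-exist}]
A coherent sheaf with complete support and zero completion is zero. If two quotients of $\cF$ with complete support have the same completion, the kernel of each therefore maps to zero in the other. This proves injectivity.

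Let $\wh\cF\to\fG$ be a formal quotient with complete support. Apply proposition \ref{prop-chow} to the annihilator of $\fG$. Some power of the ideal of $\cZ$ annihilates $\fG$. Replacing $\cX$ by the corresponding thickening of $\cZ$, we may assume that $\cX$ is complete.

Let $\fK$ be the kernel of $\wh\cF\to\fG$. Divide $\cF$ by the largest coherent subsheaf whose completion lies in $\fK$. Then $\fK$ contains the completion of no nonzero subsheaf of $\cF$, and we must show that $\fK=0$. Suppose not.

For a coherent ideal $\cI$, write $\fK[\cI]$ for the subsheaf annihilated by $\cI$. Choose $\cI$ maximal subject to $\fK[\cI]\neq0$. If two strictly larger ideals satisfied $\cI_1\cI_2\subset\cI$, we would have $\cI_2\fK[\cI]\subset\fK[\cI_1]=0$, and then $\fK[\cI]\subset\fK[\cI_2]=0$. So $V(\cI)$ is integral. Replace $\cX$, $\cF$, $\fK$ by $V(\cI)$, $\cF[\cI]$, $\fK[\cI]$, and again put $\fG=\wh\cF/\fK$. Now $\cX$ is integral, and no nonzero coherent ideal annihilates $\fK$.

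Let $\pi:\PP(\cF)\to\cX$ be the stack of invertible quotients of $\cF$. It is complete and satisfies (L) by lemma \ref{lem-ascent}. The image of $\pi^*\fK(-1)\to\wh\OO_{\PP(\cF)}$ is a formal ideal. Let $\cW\subset\PP(\cF)$ be the reduced closed substack attached to it by proposition \ref{prop-chow}, and put
\[
\cE=\ker\bigl(\cF\to\pi_*\OO_\cW(1)\bigr).
\]

Fix a chart $\Spec B\to\cX$. Every point of the projective $\wh B$-scheme $\PP(\wh\cF(B))$ specializes to a point over $V(\fm)$, so it is the generic point of an arc. Hence the closed subschemes $\cW_{\wh B}$ and $\PP(\fG(B))$ have the same points. The first is reduced, since $B\to\wh B$ is regular. By flat base change, $\wh\cE(B)$ therefore consists of the elements of $\wh\cF(B)$ which vanish in $\fG(B)\otimes k(\fp)$ for every prime $\fp$ of $\wh B$.

Consequently $\fK\subset\wh\cE$, and $\wh\cE/\fK$ vanishes at the minimal primes of the reduced ring $\wh B$. Applying proposition \ref{prop-chow} to the annihilator of $\wh\cE/\fK$, we find a nonzero coherent ideal $\cI$ with $\cI\wh\cE\subset\fK$. The subsheaf $\cI\cE$ has its completion in $\fK$, so it is zero. Then $\cI$ annihilates $\fK$, a contradiction.
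\end{proof}

\begin{cor}\label{cor-ff}
Suppose that $\cX/A$ satisfies (L), that $\cE$ and $\cG$ are coherent, and that $\cG$ has complete support. Then $\Hom(\cE,\cG)=\varprojlim\Hom(\cE,\cG/\fm^n\cG)$.
\end{cor}

\begin{proof}
Injectivity follows as above. Given $\phi:\wh\cE\to\wh\cG$, algebraize the quotient $(\phi,1):\wh\cE\oplus\wh\cG\to\wh\cG$ to a quotient $\cE\oplus\cG\to\cG'$ with complete support. The map $\cG\to\cG'$ is an isomorphism, because its completion is one. Then $\cE\to\cG'\cong\cG$ has completion $\phi$.
\end{proof}

\section{Generic base change}\label{sec-bc}

Higher cohomology need not be finite on our stacks. In degree zero, universal closedness alone is enough.

\begin{prop}\label{prop-bc}
Let $\cX$ be a stack of finite type over a noetherian domain $A$. Let $\cE$ and $\cG$ be coherent, and suppose that the support of $\cG$ is universally closed over $A$. After inverting a nonzero element of $A$, there are finitely many elements of $\Hom(\cE,\cG)$ which form a basis of $\Hom(\cE_s,\cG_s)$ for every $s\in\Spec A$.
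\end{prop}

We use generic freeness in the form of \cite[lemma 8.1]{HoR}: the quotient of a finite module over a finitely generated $A$-algebra by a finite $A$-submodule becomes free after inverting a nonzero element of $A$.

\begin{proof}
By generic flatness, the formation of $\mathcal Hom(\cE,\cG)$ commutes with passage to general fibers. So it suffices to treat $H^0(\cX,\cF)$, for $\cF$ coherent with universally closed support. Let $K$ be the fraction field of $A$. For $j=0,1$ put
\[
A^*=\varinjlim_{a\neq0}\prod_{s\in D(a)}k(s),\qquad
H^j_*(\cF)=\varinjlim_{a\neq0}\prod_{s\in D(a)}H^j(\cX_s,\cF_s).
\]
The ring $A^*$ is a $K$-algebra, so it is flat over $A$. A short exact sequence of coherent sheaves stays exact on general fibers. The natural maps
\[
\phi^j:H^j(\cX,\cF)\otimes_AA^*\longrightarrow H^j_*(\cF)
\]
therefore give a map of six-term exact sequences.

By generic freeness on a surjective chart, sections which are independent over $K$ stay independent on general fibers. So $\phi^0$ is always injective. We will prove:
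\begin{equation}\label{eq-star}
\dim_KH^0(\cX_K,\cF_K)<\infty,\quad\text{$\phi^0$ is surjective,}\quad\text{$\phi^1$ is injective.}
\end{equation}
This implies the proposition. Indeed, if a basis over $K$ failed to span $H^0(\cX_s,\cF_s)$ for a dense set of $s$, then sections outside these spans would give an element of $H^0_*(\cF)$ outside the image of $\phi^0$.

By the four lemma, \eqref{eq-star} is stable under extensions. Every coherent sheaf has a finite filtration whose graded pieces are torsion-free sheaves on integral closed substacks of its support. So we may assume that $\cX$ is integral, universally closed and dominant over $A$, and that $\cF$ is torsion-free.

\medskip

\noindent\emph{Sections over the gerbe.} Apply lemma \ref{lem-chow} to $\cY=\cX$. The morphism $f$ is closed and dominant, so $V\to M$ is faithfully flat. Shrink $U$ so that it is affine, $\cF|_\cU$ is locally free, and $V_U\to U$ is finite. Since $\cU$ is a gerbe, $V_U\to\cU$ is faithfully flat.

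Let $V'$ be an affine \'etale cover of $V_U\times_\cU V_U$. The kernel of the difference map $\Gamma(V_U,\cF)\to\Gamma(V',\cF)$ is $H^0(\cU,\cF)$, and the same holds after any affine base change on $U$. The source is a finite $\OO(U)$-module. By generic freeness we may shrink $U$ so that the kernel, image and cokernel are free. We obtain sections $e_1,\dots,e_r$ of $\cF|_\cU$ which form an $\OO(T)$-basis of $H^0(\cU_T,\cF_T)$ for every affine $U$-scheme $T$. Taking $T$ to be a geometric point, we see that they are independent in every fiber of $\cF|_\cU$.

\medskip

\noindent\emph{Bounding the poles.} Shrink $U$ again so that it is the complement of an effective Cartier divisor $D\subset M$. On the affine scheme $V_U$ there are linear forms $\lambda_i$ on $\sigma^*\cF$ with $\lambda_i(e_j)=\delta_{ij}$. For some $n$, they extend to maps $\sigma^*\cF\to\OO_V(nD)$.

Let $s$ be general, so that $D_s$ is a Cartier divisor on $M_s$, and let $c\in H^0(\cX_s,\cF_s)$. On $\cU_s$ write $c=\sum g_ie_i$, with $g_i\in\OO(U_s)$. The pullback of $g_i$ extends to the section $\lambda_i(\sigma^*c)$ of $\OO_{V_s}(nD)$. By faithful flatness,
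\[
g_i\in H^0(M_s,\OO(nD))=H^0(M,\OO(nD))\otimes k(s),
\]
where the equality holds for general $s$.

Let $j:\cU\to\cX$ be the inclusion. Let $\cF^+\subset j_*j^*\cF$ be generated by $\cF$ and the finitely many sections $ge_i$, where $g$ runs through generators of $H^0(M,\OO(nD))$. For general $s$, no nonzero section of $\cF^+_s$ vanishes on $\cU_s$. Indeed, on a chart, a nonzerodivisor vanishing off $\cU$ acts injectively on $\cF^+$, and hence on $\cF^+_s$ by generic flatness.

So the image of $H^0(\cF_s)$ in $H^0(\cF^+_s)$ lies in the span of the $ge_i$. At the generic point this gives finite dimensionality. It also shows that the image of $H^0_*(\cF)$ in $H^0_*(\cF^+)$ lies in the image of $\phi^0$. Since $\phi^0$ is injective for $\cF^+/\cF$, it is surjective for $\cF$.

\medskip

\noindent\emph{Injectivity of $\phi^1$.} Let $c=\sum_{i=1}^lc_i\otimes a_i$ be in the kernel. The classes $c_i$ define an extension
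\[
0\to\cF\to\widetilde\cF\to\OO_\cX^l\to0,
\]
and $c$ is the coboundary of some $b\in H^0(\OO_\cX^l)\otimes A^*$. Then $\phi^0(b)$ lifts to $H^0_*(\widetilde\cF)$. Both $\widetilde\cF$ and $\OO_\cX^l$ are torsion-free, so $\phi^0$ is bijective for them. Hence $b$ lifts, and $c=0$.
\end{proof}

\section{Representability over an excellent base}\label{sec-rep}

The first lemma holds over any base and needs no valuative hypothesis.

\begin{lem}\label{lem-zero}
Let $u:\cE\to\cG$ be a map of quasi-coherent sheaves on $\cX_T$. Suppose that $\cE$ is of finite type, and that $\cG$ is finitely presented and $T$-flat with complete support. Then the condition $u=0$ is represented by a closed subscheme of $T$.
\end{lem}

\begin{proof}
The question is \'etale local near a point $t\in T$. Apply the Raynaud-Gruson theorem \cite[I.3.3]{RG}, in the form of \cite[Tag 05KW]{SP}, to a surjective chart. After passing to an affine \'etale neighborhood of $t$, it gives a chart $W\to\cX_T$ covering the fiber over $t$ such that $\Gamma(W,\cG)$ is a projective $\OO(T)$-module. As the support of $\cG$ is universally closed, $W$ covers it after shrinking $T$. The condition is then the vanishing of finitely many elements of a projective module, which is a closed condition.
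\end{proof}

The kernel of a flat quotient commutes with base change, and two quotients agree when the kernel of each maps to zero in the other. So the diagonal of $Q$ is always a closed immersion. By corollary \ref{cor-crit} and \cite[IV.11.2.6]{EGA}, $Q$ is always a limit preserving fppf sheaf.

\begin{prop}\label{prop-rep}
Suppose that $S=\Spec\Lambda$ is excellent and that $\cX$ satisfies (L). Then $Q$ is an algebraic space.
\end{prop}

\begin{proof}
We use Artin's criterion in the form of \cite[Tag 07Y1]{SP}. It says that a limit preserving fppf sheaf over $\Lambda$ with representable diagonal is an algebraic space, provided that it satisfies the Rim-Schlessinger condition, its tangent spaces are finite-dimensional, its formal objects are effective, and versality is open.

\medskip

\noindent\emph{Gluing and tangent spaces.} Let $A\to B$ be any map of $\Lambda$-algebras, and let $B'\to B$ be a surjection with nilpotent kernel. Then
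\begin{equation}\label{eq-rs}
Q(A\times_BB')=Q(A)\times_{Q(B)}Q(B').
\end{equation}
This is the usual gluing of flat modules \cite[th\'eor\`eme 2.2]{Fer}, applied on charts, together with corollary \ref{cor-crit}(1). The tangent space at a quotient $\cG$ with kernel $\cE$ is $\Hom(\cE,\cG)$. It is finite-dimensional by proposition \ref{prop-bc}.

\medskip

\noindent\emph{Effectivity.} A formal object over a complete noetherian local ring comes from a quotient $\cG$ with complete support, by section \ref{sec-alg}. By the local criterion, $\cG$ is flat along the closed fiber. The non-flat locus is closed in the support and misses the closed fiber, so it is empty.

\medskip

\noindent\emph{Square-zero extensions.} Let $A=P/I$ with $P=\Lambda[t_1,\dots,t_n]$, and let $\xi\in Q(A)$ be the quotient $q:\cF_A\to\cG$. Put $A'=P/I^2$ and $J=I/I^2$. For an $A$-module $M$, a linear map $u:J\to M$ defines by pushout a square-zero extension $A_u$ of $A$ by $M$. Every such extension of $\Lambda$-algebras arises in this way. Let $D(M)$ be the set of pairs consisting of a map $u$ and a lifting of $\xi$ to $A_u$.

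Put $\cE'=\ker(\cF_{A'}\to\cG)$ and $\cE=\cE'\otimes_{A'}A$. A lifting $\cG_u$ is an extension of $\cG$ by $\cG\otimes M$. So $\cF_{A'}\to\cG_u$ induces a map $\psi:\cE\to\cG\otimes M$, whose composite with $\cF_A\otimes J\to\cE$ is $q\otimes u$. Conversely, given such a $\psi$, push out $0\to\cE'\to\cF_{A'}\to\cG\to0$ along $\psi$, and let $M$ act through the quotient $\cG$. The result is a lifting, by the local criterion of flatness. Thus
\[
D(M)=\ker\bigl(\Hom(J,M)\oplus\Hom(\cE,\cG\otimes M)\to\Hom(\cF_A\otimes J,\cG\otimes M)\bigr).
\]
In particular, $D$ is linear and left exact and commutes with filtered colimits. If $k\subset k'$ are fields over $A$, then $D(k)$ is finite-dimensional and $D(k')=D(k)\otimes_kk'$.

A $\Lambda$-derivation $P\to M$ is the same as a map $u$ together with a section $A\to A_u$. Pulling back $\xi$ along the section defines
\[
\theta_M:M^n\longrightarrow D(M),
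\]
which is natural in $M$ and hence linear. It is surjective if and only if every lifting of $\xi$ to an extension of $A$ by $M$ is pulled back along a section. Let $\Theta$ be the set of $x\in\Spec A$ for which $\theta_{k(x)}$ is surjective. We claim that $\Theta$ is open.

Restrict to an integral closed subscheme of $\Spec A$. By proposition \ref{prop-bc}, over a dense open subset the three $\Hom$ groups above, for $M=k(x)$, have bases obtained by specializing fixed elements. After shrinking, $\theta$ and the map defining $D$ are given in these bases by matrices of regular functions. The ranks of these matrices are generically constant, so $\Theta$ is constructible.

Now let $x\in\Theta$, let $(\wh A,\fm)$ be the complete local ring at $x$, and let $E$ be the injective hull of $k(x)$. The $\fm$-power torsion module $D(E)$ has the finite-dimensional socle $D(k(x))$. So it is artinian, and its Matlis dual $C$ is a finite $\wh A$-module. For $M$ of finite length, with Matlis dual $M^\vee$, left exactness gives
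\[
D(M)=D(\Hom(M^\vee,E))=\Hom(M^\vee,D(E))=\Hom(C,M).
\]
By corollary \ref{cor-ff}, $D(M)=\varprojlim D(M/\fm^iM)$ for every finite $\wh A$-module $M$. So $D=\Hom(C,-)$ on finite $\wh A$-modules, and then on all $\wh A$-modules by passing to colimits.

The transformation $\theta$ now corresponds to a map $C\to\wh A^n$. This map is injective modulo $\fm$ because $x\in\Theta$, so it is split injective. Hence $\theta_M$ is surjective for every $\wh A$-module $M$. Taking for $M$ the residue fields of the primes of $\wh A$, we see that all generizations of $x$ lie in $\Theta$. This proves the claim.

\medskip

\noindent\emph{Openness of versality.} Suppose that $\xi$ is versal at a finite type point $x$. After localizing we may assume that $x$ is closed. Let $\xi_1$ be a lifting of $\xi$ to an extension $A_1$ of $A$ by $k(x)$. By the Artin-Rees lemma, $A_1=A\times_BB'$, where $B$ and $B'$ are the quotients of $A$ and $A_1$ by a large power of the ideal of $x$. Versality gives a lifting $A\to B'$ of $A\to B$ which carries $\xi$ to $\xi_1|_{B'}$. This defines a section $A\to A_1$, which carries $\xi$ to $\xi_1$ by \eqref{eq-rs}. So $x\in\Theta$.

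Conversely, let $y\in\Theta$ be a finite type point. Consider a small extension $B'\to B$ of artinian local rings with residue field $k(y)$, a map $A\to B$ centered at $y$, and a lifting $\xi'\in Q(B')$ of $\xi_B$. By \eqref{eq-rs}, $\xi$ and $\xi'$ glue over $A\times_BB'$, which is an extension of $A$ by $k(y)$. Since $y\in\Theta$, the glued object is pulled back along a section. This gives a lifting $A\to B'$ carrying $\xi$ to $\xi'$. So $\xi$ is versal at all finite type points of the open set $\Theta$.
\end{proof}

\section{Arbitrary bases and the converse}\label{sec-lim}

To descend the criterion to a noetherian base, we show that the stacks $\cN(x)$ lie in finitely many families. We use the reduced fiber theorem of Bosch, L\"utkebohmert and Raynaud \cite{BLR}, in the form of \cite[theorem 3.5.5]{Tem}. Let $M$ be an integral noetherian scheme, and let $W\to M$ be dominant of finite type with geometrically reduced generic fiber. Then there are an alteration $M'\to M$ and a finite morphism $W'\to W\times_MM'$, which is an isomorphism on generic fibers, such that $W'\to M'$ is flat with geometrically reduced fibers.

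We also use a consequence of Serre's criterion. A flat scheme of finite type over a normal integral noetherian base is normal if its fibers are reduced and its generic fiber is normal.

\begin{lem}\label{lem-fam}
Suppose that $S$ is affine of finite type over $\ZZ$. There are a proper $S$-scheme $M$, an open $U\subset M$, and a stack $\cN$, finite over $\cX_M$ and flat over $M$, with the following properties.
\begin{enumerate}
\item Over $U$, the stack $\cN$ has a section which is dense in every fiber.
\item Let $R$ be a DVR over $S$ and let $x\in\cX(K)$. After a finite extension there is an $S$-morphism $\Spec R\to M$, with generic point in $U$, such that $\cN\times_M\Spec R\cong\cN(x)$.
\end{enumerate}
\end{lem}

\begin{proof}
After a finite extension, $x$ lifts to a fixed surjective chart. We use noetherian induction on this chart and take disjoint unions. It is then enough to treat the $K$-points of an integral affine scheme $U$ of finite type over $\cX$, where we are free to replace $U$ by a finite cover of a dense open subset.

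Let $\bar\eta$ be a geometric generic point of $U$, and let $\cN_{\bar\eta}$ be the normalization of $\cX_{\bar\eta}$ in the tautological point. It is normal and has a dense point $\tau$, whose image is an open substack $BH$. The point $\tau$ factors through the finite morphism $BH^0_{\mathrm{red}}\to BH$. As the structure sheaf is integrally closed in $\tau_*\OO$, that morphism is an isomorphism. So $H$ is smooth and connected.

Spreading out, we may assume that $U$ is normal and that we have a stack $\cN_U$, finite over $\cX_U$ and flat over $U$, with geometrically normal fibers. We may also assume that it has a section $\tau$, lifting the tautological one, which is dense in every fiber and has smooth connected stabilizers.

For any field-valued point $x\in U(K)$, the fiber $\cN_K$ is then the normalization of $\cX_K$ in $x$. Indeed, a chart of $\cN_K$ is normal, and the pullback of $\tau$ to it is a torsor over a dense open subset under a smooth connected group. So its structure sheaf is integrally closed in that of the torsor.

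Let $M$ be a projective closure of $U$, and let $\cN$ be the normalization of $\cX_M$ in $\cN_U$. Apply the reduced fiber theorem to a surjective chart $W\to\cN$, taking $M'$ normal. By Serre's criterion $W'$ is normal, so it is the normalization of $W\times_MM'$ in its generic fiber. Replace $M$ by $M'$, replace $U$ by its inverse image, and replace $\cN$ by the normalization of $\cN\times_MM'$ in its generic fiber. Over $U$ this is just a base change. Now $\cN\to M$ is flat with geometrically reduced fibers.

A point $x\in U(K)$ extends to a morphism $\Spec R\to M$. The pullback of $\cN$ is $R$-flat and normal, and its generic fiber is the normalization of $\cX_K$ in $x$. So it is $\cN(x)$.
\end{proof}

\begin{prop}\label{prop-lim}
Let $S$ be a filtered limit of affine schemes $S_\lambda$ of finite type over $\ZZ$, with least index $\alpha$. Suppose that $\cX$ is the base change of a stack $\cX_\alpha$ of finite type over $S_\alpha$. If $\cX/S$ has connected limits, then $\cX_\lambda/S_\lambda$ satisfies (L) for some $\lambda$.
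\end{prop}

\begin{proof}
Apply lemma \ref{lem-fam} to $\cX_\alpha$. Suppose that (L) fails for every $\lambda$. For each $\lambda$ we obtain a DVR $R_\lambda$ over $S_\lambda$ and a morphism $\Spec R_\lambda\to M$, with generic point in $U$, such that $\cN_{R_\lambda}$ violates the condition of definition \ref{defn-cl}. Let $\bar R_\lambda$ be the integral closure of $R_\lambda$ in an algebraic closure of its fraction field.

Choose an ultrafilter $\mathfrak u$ on the index set containing all the sets $\{\lambda:\lambda\geq\mu\}$, and form the ultraproduct
\[
R=\varinjlim_{I\in\mathfrak u}\ \prod_{\lambda\in I}\bar R_\lambda .
\]
It is a valuation ring over $S$ with algebraically closed fraction field. So it is henselian, with algebraically closed residue field. For $\mathfrak u$-almost all $\lambda$, the scheme $\Spec R_\lambda$ maps to one affine open of $M$, and we obtain a morphism $\Spec R\to M$. Its closed point lies in a given constructible subset of $M$ if and only if the closed points of almost all $\Spec R_\lambda$ do. The same holds for generic points. In particular $\cN_R$ is a degeneration.

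The set of points of $M$ where the geometric fiber of $\cN$ is connected is constructible. So is the set where the geometric fiber has a complete connected component. Indeed, over a finite cover of a dense open subset of any integral subscheme of $M$, the stack $\cN$ is a disjoint union of stacks with geometrically connected fibers, by \cite[IV.9.7.7]{EGA} applied to a presentation. Corollary \ref{cor-crit}(3) then applies to each piece.

It follows that the closed fiber of $\cN_R$ has a complete component. By hypothesis it is connected, and $\cN_R$ is complete. So almost all $\cN_{R_\lambda}$ have connected closed fiber, and almost all are complete by corollary \ref{cor-crit}(1) and (2). This is a contradiction.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm-main}]
Assume (1). It is stable under base change and (2) is local on $T$, so we may take $T=S$ affine. The stack $\cX$ and the sheaf $\cF$ descend to a base of finite type over $\ZZ$. By proposition \ref{prop-lim} we may assume that (L) holds there, and proposition \ref{prop-rep} gives (2). If $S$ is excellent, (L) alone gives (2), since locally $\cF$ descends to an affine scheme of finite type over $S$. Separatedness and local finite presentation were noted after lemma \ref{lem-zero}.

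Assume (2), and let $\cY$ be a degeneration over a henselian valuation ring $R$. Then $Q'=Q(\OO_\cY/\cX_R/R)$ is an algebraic space. If $S$ is affine, this already follows from the case $T=S$. Indeed $\cX_R$ is then affine over a noetherian model of $\cX$, on which every quasi-coherent sheaf is a union of coherent subsheaves. So $\OO_\cY$ is a quotient of $\cF_R$ for some finitely presented $\cF$ on $\cX$, and $Q'$ is closed in $Q(\cF/\cX/S)_R$ by lemma \ref{lem-zero}.

Let $H\subset Q'$ be the subfunctor of complete open and closed substacks of $\cY$. The condition that the kernel $\cI$ of a quotient be an ideal is closed, by lemma \ref{lem-zero}. The further condition $\cI=\cI^2$ is open, because $\cI/\cI^2$ is of finite type, commutes with base change and has complete support. So $H$ is a separated algebraic space. It is limit preserving and formally \'etale by corollary \ref{cor-crit}, hence \'etale over $R$.

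A complete connected component $C$ of $\cY_0$ is a rational point of the closed fiber of $H$. It lifts to an $R$-point, because $R$ is henselian. Thus $C$ is the closed fiber of a complete open and closed substack of $\cY$. As $\cY$ is irreducible, this substack is $\cY$. This proves (1).
\end{proof}

\begin{proof}[Proof of theorem \ref{thm-proper}]
Let $R$ be a valuation ring over $S$ and let $\cG_K\in Q(K)$. The image of $\cF_R$ in $\cG_K$ is $R$-flat and of finite type, so it is finitely presented by \cite[I.3.4.6]{RG}. Its support is closed in that of $\cF_R$, so it is a point of $Q(R)$. It is the only extension because $Q$ is separated.

For the second assertion we may take $S$ affine. Let $Z$ be a reduced irreducible component of $Q$, let $U\subset Z$ be a dense affine open, and let $M$ be a projective closure of $U$ over $S$. Extend the universal quotient over $U$ to a quotient of $\cF_M$. By \cite[I.5.2.2]{RG}, applied on a chart, its strict transform is flat after a blow-up of $M$ outside $U$. So $U\to Q$ extends to a morphism $M\to Q$. Since $Q$ is separated, the image is closed and therefore equals $Z$. Hence $Z$ is proper.
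\end{proof}

\section{Examples}\label{sec-ex}

\begin{proof}[Proof of corollary \ref{cor-ex}]
We check (L) on $\cN=\cN(x)$.

(1) Suppose that $\cN_0\neq\emptyset$. Lemma \ref{lem-chow}(2), applied to $\cN$, gives a finite extension $R'$ and an $R$-morphism $\Spec R'\to\cN$ with dense image. It is proper because $\cN$ is separated, so it is surjective. Thus $\cN$ is proper and $\cN_0$ has one point.

(2) A nonempty closed substack of $\cX\times_Y\Spec R$ meets the closed fiber, since its ring of functions is finite over $R$. So $\cX\to Y$ is universally closed by corollary \ref{cor-crit}(4).

Suppose that $\cN_0\neq\emptyset$. Since $Y$ is separated, the closure of the image of $x$ in $Y_R$ is a section. Then $\cN$ is finite over the corresponding stack $\cX\times_Y\Spec R$, so it is universally closed. The ring $H^0(\cN,\OO)\subset K$ is finite over $R$, so it equals $R$. Let $\pi$ be a uniformizer. Since $H^1(\cN,\OO)$ is finite, the exact sequences
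\[
0\to R/\pi^n\to H^0(\cN,\OO/\pi^n)\to H^1(\cN,\OO)[\pi^n]\to0
\]
give $\varprojlim H^0(\cN,\OO/\pi^n)=R$. This ring has no nontrivial idempotents, so $\cN_0$ is connected.

(3) After a finite extension, $x$ is isomorphic to a point $x'\in\cX(k)$. Let $\cN'$ be the normalization of $\cX$ in $x'$. As $k\to R$ is regular and $R$ is normal, $\cN=\cN'\times_k\Spec R$. So $\cN_0$ is nonempty and irreducible. Since $\cN_0$ is nonempty for every $x$, corollary \ref{cor-crit}(4) shows that $\cX$ is universally closed. Hence so is $\cN$.
\end{proof}

For the stacks and the functor considered by Olsson and Starr, the criterion says that their separation hypothesis is necessary.

\begin{prop}
Let complete mean proper. Suppose that $S$ is excellent and that $\cX$ has quasi-finite diagonal. Then $\cX/S$ has connected limits if and only if it is separated.
\end{prop}

\begin{proof}
One direction is the proof of corollary \ref{cor-ex}(1). For the other, let $x,y\in\cX(R)$ and fix an isomorphism $x_K\cong y_K$. Both points, and the isomorphism, lift to $\cN=\cN(x_K)$. By flatness $\cN_0$ has dimension zero. As its stabilizers are finite, it is proper. So $\cN$ is proper over $R$, and the isomorphism extends.
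\end{proof}

In the remaining examples, complete means universally closed.

\medskip

\textbf{Example:} The existence theorem can fail when the Quot functors are representable. Let $E$ be an elliptic curve over $A=\mathbb C[[t]]$, and let $G\to E$ be the dilatation of $E$ at the origin of its closed fiber. Thus $G$ is a smooth separated group scheme with the same generic fiber as $E$ and with closed fiber $\mathbb G_a$. The stack $\cX=[E/G]$ is smooth and universally closed over $A$. Its generic fiber is a point, and $\cX_0=E_0\times B\mathbb G_a$.

Let $R$ be a DVR over $A$. If $t\neq0$ in $R$, then $\cN(x)=\cX_R$. If $t=0$ in $R$, then $\cN(x)=B\mathbb G_{a,R}$. So $\cX$ has connected limits.

A nontrivial $\mu_2$-torsor on $E_0$ pulls back to $\cX_0$ and lifts to all infinitesimal neighborhoods, giving a formal line bundle. An algebraization would pull back to a line bundle on $E$ which is trivial on the generic fiber and nontrivial on $E_0$. There is no such line bundle, since $E$ is regular and $E_0$ is an integral principal divisor.

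\medskip

\textbf{Example:} The criterion concerns all sheaves together, and a single Quot functor may be representable when it fails. Let $S$ be the spectrum of a DVR. Let $G$ be obtained from the constant group $\ZZ/2$ by deleting the nontrivial point of the closed fiber. Then $Q(\OO/BG/S)=S\sqcup S$. However, the double cover $[(\ZZ/2)/G]\to BG$ is $S$ with a doubled closed point. It is a degeneration violating definition \ref{defn-cl}.

\medskip

\textbf{Example:} Quasi-compactness is needed in theorem \ref{thm-main}. For each prime $p$, let $\cX_p$ be the quotient stack of $\Spec\ZZ[u,v]/(uv-p)$ by $\mathbb G_m$, acting with weights $(1,-1)$. Its open substack $u\neq0$ is $S=\Spec\ZZ$. Glue all the $\cX_p$ along $S$ to get a stack $\cX$ locally of finite type.

Over $\ZZ_{(p)}$, the stack $\cX$ agrees with $\cX_p$, which has good moduli space $S$. So the condition of definition \ref{defn-cl} holds. But $\cX$ is universally closed over $\mathbb Q$ and over no nonempty open subset of $S$, since the union of the points $u=v=0$ is closed in $\cX$. The identity quotient of $\OO_\cX$ over $\mathbb Q$ therefore does not spread out, and $Q(\OO_\cX/\cX/S)$ is not locally of finite presentation.

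\end{document}
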